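\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\MB}{\mathcal M_B}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cir}[1]{\langle #1\rangle}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\real}{Re}

\title[Classification of wild character varieties of the affine line]{The Fourier transform and the classification of wild character varieties of the affine line}
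\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite collection of Stokes circles at infinity defines a family of wild character varieties, indexed by multiplicities and formal monodromies. We classify these families, with no restriction on the ramification or the levels. Two nondegenerate families are isomorphic, member by member and as abstract algebraic varieties, if and only if the collections are related by Fourier transforms, polynomial twists and admissible deformations. A complete invariant is the framed link at infinity. The main tool is a limit formula which recovers all the coloured HOMFLY polynomials of this link from counts of Stokes data over finite fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wild character varieties are the moduli spaces of Stokes data of irregular connections \cite{Boa14,BY15}. Connections with different ranks and singularities can have isomorphic moduli spaces. P.~Boalch has proposed to regard them as different representations of one abstract object, and to classify these objects in the way that one classifies Lie groups \cite{Boa18}; see also \cite[\S1]{Dou26}.

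In genus zero the main source of such isomorphisms is the Fourier transform. Its effect on Stokes data was described by Malgrange \cite{Mal91} and by T.~Mochizuki \cite{Moc18}. Dou\c cot and Hohl \cite{DH24,DH26} deduced explicit algebraic isomorphisms of wild character varieties for irregular classes with one level, and isomorphisms in the simply-laced case were constructed in \cite{Boa15}. Two further sources are the twists by rank one connections and the admissible deformations, which were classified in \cite{BDR25}.

All these results construct isomorphisms. A classification also needs the converse statement, that spaces which are not related by the known operations are different. The usual invariant, the diagram of \cite{BY20,Dou21}, does not suffice for this (see \S\ref{ex:diagram}). In this article we prove the converse for the families of wild character varieties of the affine line.

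\subsection*{The setting}
A \emph{collection} is a tuple $\Lambda=(I_1,\dots,I_m)$ of distinct Stokes circles at $\infty$. Slopes, ramification orders and levels are arbitrary. Recall that a generic linear automorphism of the Weyl algebra moves all the singularities of a given holonomic module to $\infty$ (see \cite{Dou21}).

For $n\in\Z_{\ge0}^m$, let $\fM_n(\Lambda)$ be the moduli stack of Stokes data of connections on $\mathbb A^1$ with irregular class $\sum n_iI_i$. Fixing the conjugacy class $\mathcal C\subset\prod_i\GL_{n_i}(\C)$ of the formal monodromy, whose sign is normalised in \S\ref{sec:stacks}, gives the symplectic wild character variety $\MB(\Lambda,\mathcal C)$. Thus $\Lambda$ plays the role of a quiver, and $\mathcal C$ that of a dimension vector together with a parameter.

A \emph{transformation} is a composition of Fourier transforms and twists by $e^{p(z)}$, with $p$ a polynomial. These operations generate the automorphism group of the Weyl algebra \cite{Dix68}. Two collections are \emph{equivalent} if they are related by transformations and admissible deformations. A collection is \emph{degenerate} if some transformation moves all its circles to finite distance. The corresponding modules then become supported at points, so that there are no moduli, and we exclude this case.

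Finally, each circle $\cir f$ defines a branch $w=f'(z)$ at infinity in $\C^2$. These branches meet a large sphere in an oriented, ordered and framed link $\mathbb L(\Lambda)$, the \emph{link at infinity} (see \S\ref{sec:fourier}).

\subsection*{Main results}

\begin{thm}[see \S\ref{sec:proofs}]\label{thm:main}
For nondegenerate collections $\Lambda$ and $\Lambda'$ of $m$ circles, the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\Lambda$ and $\Lambda'$ are equivalent.
\item For every $n$ there is an isomorphism $\fM_n(\Lambda)\cong\fM_n(\Lambda')$ preserving the conjugacy class of the formal monodromy.
\item For every $n$ and every generic semisimple class $\mathcal C$, the algebraic varieties $\MB(\Lambda,\mathcal C)$ and $\MB(\Lambda',\mathcal C)$ are isomorphic.
\item The framed links $\mathbb L(\Lambda)$ and $\mathbb L(\Lambda')$ are isotopic.
\end{enumerate}
\end{thm}

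The main implication is (c)$\Rightarrow$(a). The isomorphisms in (c) need not be symplectic, nor compatible with one another. The implication (a)$\Rightarrow$(b) is proved in \cite{DH24} for the Fourier transform of the classes considered there, and is implicit in \cite{Moc18}. We include a short proof.

For stacks it is enough to consider the multiples of a single irregular class. Let $B$ be the linking matrix of $\mathbb L(\Lambda)$. The \emph{fundamental region} of $\Lambda$ is the set of $n\in\Z_{>0}^m$ such that all entries of $Bn$ are nonnegative. It is nonempty when $\Lambda$ is nondegenerate.

\begin{thm}[see \S\ref{sec:proofs}]\label{thm:ray}
Two nondegenerate collections $\Lambda,\Lambda'$ of $m$ circles are equivalent in each of the following cases.
\begin{enumerate}[\rm(i)]
\item For some $n$ in both fundamental regions and infinitely many $t$, there is an isomorphism $\fM_{tn}(\Lambda)\cong\fM_{tn}(\Lambda')$ preserving the conjugacy class of the formal monodromy.
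\item One has $m=1$, and the stacks $\fM_n(\Lambda)$ and $\fM_n(\Lambda')$ are isomorphic for infinitely many $n$.
\end{enumerate}
\end{thm}

Let us explain the idea of the proofs. Stokes data can be seen as sheaves attached to a Legendrian link \cite{STWZ19}, and counting objects of this kind over $\F_q$ is known to produce the extreme coefficient, in the variable $a$, of a HOMFLY polynomial. See \cite{STZ17}, and \cite{LR20} for higher rank; related formulas and conjectures for wild character varieties are in \cite{HMW19,CDDNP20}. In our normalisation, the counts give the value at $a=0$ of the coloured HOMFLY invariant $P_\Lambda(\lambda;a,u)$, where $u=q^{-1}$. This value can vanish on a component of the link for every nonempty colour, so it seems to lose a lot of information.

Our main observation is that nothing is lost. When large rectangles with $\ell$ rows are added to the colours, the value at $a=0$ converges to the value at $a=u^\ell$. Write $(u)_j=\prod_{i=1}^j(1-u^i)$.

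\begin{thm}[see Theorem~\ref{thm:limit} for the precise statement]
Let $\Lambda$ be nondegenerate and let $n$ lie in its fundamental region. Let $\mu_1,\dots,\mu_m$ be partitions with at most $\ell$ rows, and add $tn_i$ columns of height $\ell$ to $\mu_i$ to obtain $\lambda_i(t)$. Up to an explicit power of $u$, the series $P_\Lambda(\lambda(t);0,u)$ converges $u$-adically, as $t\to\infty$, to
\[
\frac{(u)_1\cdots(u)_{\ell-1}}{(u)_\infty^\ell}\,P_\Lambda(\mu;u^\ell,u).
\]
\end{thm}

Hence the wild character varieties determine all the coloured HOMFLY polynomials of the link, and in particular its coloured Jones polynomials. We then show that these polynomials determine $\Lambda$ up to equivalence.

\subsection*{Outlook}
Our theorems classify families. They do not classify individual members, between which there are further isomorphisms, coming for instance from M\"obius transformations. Point counts cannot settle that finer problem, as \S\ref{ex:cable} shows. It would also be interesting to lift the limit formula to cohomology.

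\subsection*{Structure of the article}
Section~\ref{sec:formal} deals with formal data and Section~\ref{sec:stokes} with Stokes data. In Section~\ref{sec:counts} we count points and prove the limit formula. The classification is proved in Section~\ref{sec:class}, and Section~\ref{sec:examples} contains examples.

\section{Formal data and links at infinity}\label{sec:formal}

\subsection{Stokes circles and their trees}

An exponent at $\infty$ is a finite sum $f=\sum c_kz^k$ with $k\in\Q_{>0}$. Its \emph{slope} is $\deg f$, where we put $\deg0=0$. The Stokes circle $I=\cir f$ corresponds to the set of Galois conjugates of $f$. We denote them by $f_a$, $a\in I$. Their number is $r=r_I=\ram I$.

The \emph{levels} $k_1>\dots>k_g$ of $I$ are the positive numbers of the form $\deg(f_a-f_b)$. Let $\rho_t$ be the least common denominator of $k_1,\dots,k_t$, so that $1=\rho_0<\rho_1<\dots<\rho_g=r$. For $k\ge0$ put
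\[
\alpha_I(k)=\frac1r\sum_{b\in I}\max\big(k,\deg(f_a-f_b)\big)-1 .
\]
This is a version of the skewness of \cite{FJ07}. It equals $k-1$ for $k\ge k_1$, and has derivative $1/\rho_t$ on $(k_{t+1},k_t)$, where $k_{g+1}=0$. Summation by parts gives
\begin{equation}\label{eq:parts}
\sum_{t=1}^g(\rho_t-\rho_{t-1})\,\alpha_I(k_t)=r\alpha_I(0)+1 .
\end{equation}
The \emph{contact} of two circles is $k_{IJ}=\min_{a\in I,b\in J}\deg(f_a-f_b)$, so that $k_{II}=0$. By the ultrametric inequality,
\begin{equation}\label{eq:B}
B_{IJ}:=\sum_{a\in I,\,b\in J}\big(\deg(f_a-f_b)-1\big)=r_Ir_J\,\alpha_I(k_{IJ}).
\end{equation}
For a collection we write $r_i,k_{ij},B_{ij}$, and we view $B$ as a symmetric bilinear form on $\Z^m$. It encodes the core diagram of \cite{BY20}.

An \emph{admissible deformation} is a connected family of collections along which the ramification orders and all the numbers $\deg(f_a-f_b)$ are constant. By \cite[Theorem~1.1 and \S3]{BDR25}, two collections are admissible deformations of each other if and only if corresponding circles have the same levels and corresponding pairs have the same contacts. As $\alpha_I$ is strictly increasing, \eqref{eq:B} gives:

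\begin{lemma}\label{lem:deform}
If $B=B'$, and $I_i$ and $I_i'$ have the same levels for each $i$, then $\Lambda'$ is an admissible deformation of $\Lambda$.
\end{lemma}

The \emph{tree} of $\Lambda$ is obtained from $m$ half-lines $[0,\infty)$ by gluing the $i$-th to the $j$-th along $[k_{ij},\infty)$. Its \emph{leaves} are the $m$ points of height $0$. Its \emph{vertices} are the branch points and the points of the $i$-th half-line whose height is a level of $I_i$. Leaves do not count as vertices. We denote the height of a vertex $v$ by $k_v$, the greatest such height by $k_{\rm top}$, the length of an edge $e$ by $|e|$, and the unbounded edge by $0$. In a formula attached to a vertex $v$, the letter $e$ denotes the edge just above $v$, and $c$ runs over the edges just below $v$.

An edge $e$ on the $i$-th half-line has an \emph{index} $\rho_e$, the least common denominator of the levels of $I_i$ above it. To the point $v$ of height $k$ on this half-line we attach the vector
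\[
L(v)=\big(r_j\,\alpha_{I_i}(\max(k,k_{ij}))\big)_{1\le j\le m}\in\Q^m .
\]
Neither depends on the choice of $i$. Given $n$, put $N=\sum n_ir_i$. The function $n\cdot L$ equals $(k_{\rm top}-1)N$ at the highest vertex and $(Bn)_i/r_i$ at the $i$-th leaf. Its derivative along $e$ with respect to the height is
\begin{equation}\label{eq:flow}
x_e=\frac1{\rho_e}\sum_{i\text{ below }e}n_ir_i .
\end{equation}
We call $n\in\Z^m_{>0}$ \emph{ample} if $n\cdot L(v)>0$ for every vertex $v$. The ample vectors are the integral points of an open cone, and they include the fundamental region.

\subsection{Fourier transforms and twists}\label{sec:fourier}

A holonomic module on $\mathbb A^1$ defines a local system on every Stokes circle at every point of $\mathbb P^1$. On a tame circle at finite distance one takes the vanishing cycles. The module is a connection on $\mathbb A^1$ exactly when these local systems vanish at finite distance.

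A twist sends $\cir f$ to $\cir{f+p}$ at $\infty$ and fixes the other circles. For the Fourier transform we use the stationary phase formula \cite{Mal91,Sab08}, in the following form (see \cite{Dou21}).
\begin{itemize}
\item The Fourier transform permutes the circles by the Legendre transform, that is, by the action of $(z,w)\mapsto(w,-z)$ on the branches $w=f'(z)$. Branches are taken modulo terms which do not affect the polar part of $f$, and the tame circle at $z_0\in\C$ corresponds to the line $z=z_0$.
\item A circle at $\infty$ of slope $k>1$ and ramification $r$ goes to a circle at $\infty$ of slope $k/(k-1)$ and ramification $r(k-1)$. The circles at $\infty$ of slope $\le1$ are exchanged with the circles at finite distance.
\item If $I$ goes to $\widehat I$, then the local system of the transform on $\widehat I$ is that of the initial module on $I$, with monodromy multiplied by $(-1)^{\ram I+\ram\widehat I}$.
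\end{itemize}

Let $\Lambda$ be a collection. For $|z|=R\gg0$ the values $f_a(z)$ trace a closed positive braid $\beta$, the \emph{Stokes braid}. We frame it by adding a small constant to the exponents. Its crossings occur where two of the functions $\real f_a$ change order. The link $\mathbb L(\Lambda)$ is the closed braid traced by the $f_a'(z)$ in the boundary of a large bidisc, framed by the branches $w=f_a'(z)+1/z$. Since $zf'$ is an admissible deformation of $f$, this link is obtained from $\beta$ by one negative full twist of the solid torus. Its linking matrix is $B$.

\begin{lemma}\label{lem:link}
Equivalent collections have isotopic framed links, and hence the same matrix $B$.
\end{lemma}

\begin{proof}
This is clear for admissible deformations. A transformation taking $\Lambda$ to a collection $\Lambda'$ acts on $\C^2$ by a polynomial automorphism which preserves $w\,dz$ up to an exact form. It therefore preserves the residue of $w\,dz$ on each branch. So if $\cir f$ goes to $\cir{\widehat f}$, the branch of $f$ and its push-off go to branches
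\[
w=\widehat f'(z)+o(1/z),\qquad w=\widehat f'(z)+c/z+o(1/z),\qquad c\ne0,
\]
of degree $\ram\widehat f$ over the $z$-line. These define $\mathbb L(\Lambda')$. It remains to recall that links at infinity are invariant under polynomial automorphisms \cite{Neu89}.
\end{proof}

\subsection{Normal forms}

Call a circle at $\infty$ \emph{reduced} if its slope is greater than $2$ and is not an integer. Its slope is then its first level $k_1$.

\begin{lemma}\label{lem:dichotomy}
Every circle $I$ at $\infty$ satisfies exactly one of the following conditions.
\begin{enumerate}[\rm(i)]
\item $B_{II}>0$, and some transformation takes $I$ to a reduced circle.
\item $B_{II}<0$, and some transformation takes $I$ to finite distance.
\end{enumerate}
In case {\rm(i)} every transform of $I$ lies at $\infty$.
\end{lemma}

\begin{proof}
After a twist, the slope $k$ is zero or is not an integer. If $k<1$, the Fourier transform takes $I$ to finite distance. If $1<k<2$, it lowers the ramification, and we repeat. If $k>2$, then $I$ is reduced, and $\alpha_I(0)\ge k_1-1-k_1/\rho_1>0$. A circle at finite distance can be transformed into one of slope $\le1$ at $\infty$, for which $B_{II}<0$. We conclude by Lemma~\ref{lem:link}.
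\end{proof}

We call $I$ \emph{positive} in case (i) and \emph{negative} in case (ii). If $I$ is positive, then $\alpha_I>0$ everywhere, so $B_{IJ}>0$ for all $J$.

Suppose that $I_1$ is negative. Move it to finite distance, twist by $z^{d+1}$ for a large integer $d$, and apply the Fourier transform. The result is a collection, which we say is in \emph{normal form}. Its index set splits as $S_0\sqcup S_1$ with $1\in S_0$. The circles in $S_0$ have slope $\le1$, and those in $S_1$ share a leading term of degree $(d+1)/d$. For $i,i'\in S_0$ and $j,j'\in S_1$, formula \eqref{eq:B} gives
\begin{equation}\label{eq:normal}
-r_ir_{i'}\le B_{ii'}\le0,\qquad B_{ij}=\frac{r_ir_j}{d},\qquad B_{jj'}\ge-\frac{r_jr_{j'}}{d^2}.
\end{equation}
The last inequality holds because $\alpha_{I_j}(0)\ge\frac1d-\frac{d+1}{d^2}$.

\begin{lemma}\label{lem:fundamental}
The fundamental region of a nondegenerate collection is nonempty.
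\end{lemma}

\begin{proof}
If all circles are positive, then so are all entries of $B$. Otherwise we renumber the circles and pass to a normal form, in which $S_1\neq\emptyset$ by nondegeneracy. Choose $n$ with $d\sum_{S_0}n_ir_i=\sum_{S_1}n_jr_j$, and apply \eqref{eq:normal}.
\end{proof}

\section{Stokes data and wild character varieties}\label{sec:stokes}

\subsection{Moduli stacks}\label{sec:stacks}

We describe Stokes data by Stokes filtrations; see \cite{Boa21} for the equivalence with Stokes local systems. An object of $\fM_n(\Lambda)$ is a vector space $V$ of dimension $N$, together with a partial flag for each sector between consecutive Stokes directions. The graded pieces of the flag are indexed by the exponents $f_a$ in their order of dominance, and have dimension $n_i$ for $a\in I_i$. Any two consecutive flags are required to be split by a common grading $V=\bigoplus V_a$. This defines a quotient stack over $\Z$.

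The graded pieces of consecutive flags are canonically identified, so they form a local system of rank $n_i$ on each circle $I_i$. We define the \emph{formal monodromy} $h_i$ to be $(-1)^{r_i-1}$ times its monodromy. With this sign one has $\prod_i\det h_i=1$, and by \S\ref{sec:fourier} transformations preserve the conjugacy classes of the $h_i$.

A semisimple class $\mathcal C\subset\prod\GL_{n_i}(\C)$ is \emph{generic} if its eigenvalues, counted with multiplicity, have product $1$, and no nonempty proper subfamily has product $1$. Generic classes exist with any prescribed multiplicities of eigenvalues (cf.\ \cite[\S2.1]{HLRV11}). All objects with formal monodromy in a generic class are simple.

We use the following consequences of \cite{Boa14,BY15}, for spaces which are nonempty. The stack $\fM_n(\Lambda)$ is smooth over $\C$, of pure dimension $B(n,n)$. For generic $\mathcal C$ with centraliser $Z(\mathcal C)$, the reduced substack $\{h\in\mathcal C\}$ is a $\mathbb G_m$-gerbe over the smooth affine variety $\MB(\Lambda,\mathcal C)$, and
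\begin{equation}\label{eq:dim}
\dim\MB(\Lambda,\mathcal C)=B(n,n)+2-\dim Z(\mathcal C).
\end{equation}

\subsection{Isomorphisms between equivalent collections}

The reader interested only in the converse direction may skip this subsection.

\begin{prop}\label{prop:algebraic}
If $\Lambda$ and $\Lambda'$ are equivalent, then for every $n$ there is an isomorphism $\fM_n(\Lambda)\cong\fM_n(\Lambda')$ over $\C$ preserving the conjugacy class of the formal monodromy.
\end{prop}

\begin{proof}
Under a small admissible deformation a Stokes direction splits into several. This factors the relative position of the two adjacent flags as a reduced product. The intermediate flags are uniquely determined, so neither the stack nor $h$ changes (cf.\ \cite[Corollary~1.2]{BDR25}).

Now let $\Lambda'=\varphi\Lambda$ for a transformation $\varphi$. By the Riemann--Hilbert--Birkhoff correspondence and \S\ref{sec:fourier}, $\varphi$ gives an equivalence between the groupoids of complex points which preserves the class of $h$. Both stacks are smooth of the same dimension. By Zariski's main theorem, it suffices to show that this equivalence is induced by a morphism.

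Choose a ray in each sector. To Stokes data on $V$ attach the following quotient $F$ of the constant sheaf $V$ on $\C\times\R$. For $|z|\ge R$ between two consecutive rays, its stalk at $(z,t)$ is $V/\bigoplus_{t+\real f_a(z)<0}V_a$, where the grading splits the two flags. This does not depend on the grading. For $|z|<R$, the stalk is $V$ if $t\ge t_0$ and zero otherwise, where $t_0$ is large. We use three facts.
\begin{itemize}
\item $F$ represents the enhanced solution complex of the connection \cite[\S9.8]{DK16}, \cite[\S3]{KT23}.
\item The enhanced solution complex of the transformed module is represented by $K_\varphi F$, where $K_\varphi$ is the corresponding composition of enhanced Fourier--Sato transforms and shifts of $t$ by $\real p(z)$ \cite{KS16}.
\item If two such complexes $G,G'$ represent the same enhanced ind-sheaf, then they are interleaved \cite[\S4.7]{DK16}, \cite[\S1.7]{DK18}. This means that, for some $c$, there are maps $G\to T_cG'$ and $G'\to T_cG$ whose composites are the canonical maps $\tau_{2c}\colon\mathrm{id}\to T_{2c}$. Here $T_c$ is the translation by $c$ in $t$.
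\end{itemize}

Take a family of Stokes data over a smooth affine variety $S$. Then $F$ is a sheaf of $\mathcal O(S)$-modules. The complex $G=K_\varphi F$ is semialgebraically constructible with perfect stalks, and its formation commutes with base change. For each $s\in S(\C)$, its fibre $G_s$ is interleaved with the sheaf $F'_s$ attached to the transformed Stokes data.

Let $\pi\colon\C\times\R\to\C$ be the projection. The cone of $\tau_c$ is a convolution with the constant sheaf on $[0,c)$, up to a shift, so $R\pi_*\tau_c$ is invertible. Hence $R\pi_*G_s\cong R\pi_*F'_s$ is a constant sheaf in degree $0$, for every $s$. It follows that $R\pi_*G$ is constant, and that its value is a vector bundle $V'$ on $S$. By adjunction, $V'$ maps to each stalk of $G$.

Fix a ray which is not a Stokes direction for $\Lambda'$. Choose a semialgebraic stratification, adapted to $G$, of the half-plane above it. Between two consecutive graphs $t=-\real f_a$ of exponents of $\Lambda'$, choose a semialgebraic graph $\gamma$ whose vertical distance to both, and to every one-dimensional stratum, tends to infinity. Far out on $\gamma$, the stalk of $G$ and the map from $V'$ are constant. Denote them by $V'\to G_\gamma$.

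For each $s$ and $c$, the maps $\tau_c$ of $G_s$ and $F'_s$ are invertible within bounded distance of $\gamma$, far enough out. So the interleaving identifies $V'_s\to G_{\gamma,s}$ with the quotient of $V'_s$ by the corresponding step of the transformed Stokes flag. Thus $G_\gamma$ is a quotient vector bundle of $V'$. The transformed flags therefore form an algebraic family over $S$, naturally in the given family. This is the required morphism.
\end{proof}

\section{Point counts and coloured HOMFLY polynomials}\label{sec:counts}

\subsection{A state sum}

We use the symmetric functions $s_\lambda,h_j,p_j$ and the plethysm $p_j\circ{}$ of \cite{Mac95}. The plethysm does not act on coefficients. For a partition $\lambda$ put
\[
\|\lambda\|^2=\sum_j\lambda_j^2,\qquad b(\lambda)=\sum_j(j-1)\lambda_j,\qquad
\kappa(\lambda)=\tfrac12\|\lambda\|^2-b(\lambda)-\tfrac12|\lambda| .
\]
Thus $\kappa(\lambda)$ is the sum of the contents $\mathrm{ct}(\square)$ of the boxes. Let $u=q^{-1}$ and $H_\lambda(u)=\prod_\square(1-u^{\mathrm{hook}(\square)})$, and define $\nabla^ks_\lambda=q^{k\kappa(\lambda)}s_\lambda$.

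Normalise the Hecke algebra so that its generators have eigenvalues $q^{1/2}$ and $-q^{-1/2}$. The full twist then acts on the representation $\lambda$ by $q^{\kappa(\lambda)}$. Let $\lambda=(\lambda_1,\dots,\lambda_m)$ be a tuple of partitions, and put $|\lambda|=(|\lambda_i|)_i$. Replace the $i$-th component of $\beta$ by $|\lambda_i|$ parallel copies, and insert a primitive idempotent of type $\lambda_i$. Let $\Phi(\lambda)$ be the symmetric function whose coefficient of $s_\nu$ is the trace of the resulting element in the representation $\nu$.

One computes $\Phi(\lambda)=\Phi_0$ along the tree. Start with $\Phi_c=s_{\lambda_i}$ on the edge ending at the $i$-th leaf, and at each vertex put
\begin{equation}\label{eq:cabling}
\Phi_e=\nabla^{\rho_ek_v}\prod_c p_{\rho_c/\rho_e}\circ\big(\nabla^{-\rho_ck_v}\Phi_c\big).
\end{equation}
This is the cabling formula of Rosso and Jones \cite{RJ93,LZ10,MM08}, whose proof we recall. The edge $e$ corresponds to a tube of strands which closes after $\rho_e$ turns. It contains $\rho_c/\rho_e$ smaller tubes for each $c$, and these are rotated rigidly through the angle $2\pi\rho_ek_v$. A power of this rotation is a product of full twists. On each multiplicity space the rotation is therefore the power of $q$ shown in \eqref{eq:cabling}, times an operator of finite order. The trace of that operator can be computed at $q=1$, where it gives the product of plethysms.

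Let $\mathrm{ev}_a$ be the specialisation $p_j\mapsto u^{j/2}(1-a^j)/(1-u^j)$. The coloured HOMFLY invariant of the framed link $\mathbb L(\Lambda)$ is
\[
P_\Lambda(\lambda;a,u)=\mathrm{ev}_a\big(\nabla^{-1}\Phi(\lambda)\big);
\]
see \cite{LZ10,MM08}. The operator $\nabla^{-1}$ is the negative full twist, and the power of $a$ coming from its effect on the framing is included in $\mathrm{ev}_a$. This is a polynomial in $a$. An empty colour deletes the corresponding component. By Lemma~\ref{lem:link}, equivalent collections have the same $P_\Lambda$.

A \emph{state} assigns a partition $\lambda_e$ to each edge. It is equal to $\lambda_i$ on the edge ending at the $i$-th leaf, and at each vertex it satisfies
\begin{equation}\label{eq:dominance}
\rho_e\lambda_e\trianglelefteq\sum_c\rho_c\lambda_c
\end{equation}
in the dominance order. Here partitions are added as vectors. Let $\omega$ be the product, over all vertices, of the coefficients of $s_{\lambda_e}$ in $\prod_cp_{\rho_c/\rho_e}\circ s_{\lambda_c}$. Such a coefficient vanishes unless \eqref{eq:dominance} holds, and it is $1$ in the case of equality. By \eqref{eq:cabling} and the hook-content formula,
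\begin{equation}\label{eq:statesum}
P_\Lambda(\lambda;a,u)=\sum_{\text{states}}\omega\,u^X\,\frac{\prod_{\square\in\lambda_0}(1-au^{\mathrm{ct}(\square)})}{H_{\lambda_0}(u)},
\end{equation}
where
\begin{align}
X&=\tfrac12\|\lambda_0\|^2-\sum_vk_v\Big(\rho_e\kappa(\lambda_e)-\sum_c\rho_c\kappa(\lambda_c)\Big)\label{eq:X1}\\
&=-\tfrac12\Big((k_{\rm top}-1)\|\lambda_0\|^2-\sum_{e\ne0}\rho_e|e|\,\|\lambda_e\|^2\Big)+Y\label{eq:X2}
\end{align}
and $Y=\sum_vk_v\big(\rho_eb(\lambda_e)-\sum_c\rho_cb(\lambda_c)\big)$. By \eqref{eq:dominance} we have $Y\ge0$.

For colours with at most $\ell$ rows, the $\mathfrak{sl}_\ell$ invariant of the link is
\[
J_\ell(\mu)=u^{B(|\mu|,|\mu|)/2\ell}\,P_\Lambda(\mu;u^\ell,u).
\]
Only states with at most $\ell$ rows contribute to it. It is unchanged when $\mathbf 1=(1^\ell)$ is added to a colour, as one sees from \eqref{eq:X2} by adding the corresponding multiples \eqref{eq:flow} of $\mathbf 1$ along the tree. So $J_\ell$ is defined for all dominant weights $\mu_i\in\Z^\ell$.

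\subsection{Counting Stokes data}

The irreducible characters of $\GL_N(\F_q)$ are indexed by functions $\sigma\mapsto\lambda^\sigma$ with $\sum d(\sigma)|\lambda^\sigma|=N$. Here $\sigma$ runs over the cuspidal representations of the groups $\GL_{d(\sigma)}(\F_q)$, and $\lambda^\sigma$ is a partition. We use the convention that the trivial character corresponds to one row. Green's degree formula \cite[Ch.~IV]{Mac95} then reads
\begin{equation}\label{eq:green}
\frac{\chi(1)}{|\GL_N(\F_q)|}=q^{-N^2/2}\prod_\sigma\frac{u^{d(\sigma)\|\lambda^\sigma\|^2/2}}{H_{\lambda^\sigma}(u^{d(\sigma)})}.
\end{equation}

\begin{prop}\label{prop:count}
Let $\chi_i$ be the irreducible character of $\GL_{n_i}(\F_q)$ with label $(\lambda_i^\sigma)_\sigma$. Then
\[
\sum_{x\in\fM_n(\Lambda)(\F_q)}\frac{\prod_i\chi_i(h_i(x))}{|\Aut x|}
=q^{B(n,n)/2}\prod_\sigma P_\Lambda\big(\lambda_1^\sigma,\dots,\lambda_m^\sigma;0,q^{-d(\sigma)}\big).
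\]
\end{prop}

\begin{proof}
A parabolically induced representation $\pi_1\times\dots\times\pi_k$ is the space of sections of a homogeneous bundle on a set of partial flags. Summation over complementary subspaces, with the canonical identification of graded pieces, defines maps $\pi\times\pi'\to\pi'\times\pi$. They form a braiding \cite{JS95}. For representations of $\GL_d$ and $\GL_{d'}$ we divide this map by $q^{dd'/2}$, and we call the result $\mathsf c$.

Colour the strands of $\beta$ by the $\chi_i$. Expanding the trace of $\beta$ gives a sum over closed sequences of flags, that is, over Stokes data on $\F_q^N$. The weighted number of crossings is $B(n,n)+N^2$. So the left-hand side, with the monodromies $(-1)^{r_i-1}h_i$ in place of the $h_i$, equals
\begin{equation}\label{eq:trace}
q^{(B(n,n)+N^2)/2}\,\mathrm{tr}(\beta)/|\GL_N(\F_q)| .
\end{equation}

We now compute $\mathsf c$ on cuspidal representations. Counting complementary subspaces shows that $\mathrm{tr}(\mathsf c^2)=\dim(\sigma\times\sigma')$. If $\sigma\ne\sigma'$, then $\sigma\times\sigma'$ is irreducible, so $\mathsf c^2=1$. The representation $\sigma\times\sigma$ has two components, whose dimensions have ratio $q^d$, with $d=d(\sigma)$. On it $\mathsf c$ is self-adjoint and has trace zero. Its eigenvalues are therefore $\eta q^{d/2}$ on the smaller component and $-\eta q^{-d/2}$ on the larger, where $\eta$ is the sign of $\mathrm{tr}(\mathsf c^3)$. Three pairwise complementary subspaces have monodromy $-1$, so $\eta$ is the scalar $\sigma(-1)$. The operators $\eta\mathsf c$ are thus the standard generators of the Hecke algebra $\mathrm{End}(\sigma^{\times k})$, with parameter $q^d$.

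Write each $\chi_i$ as a product over $\sigma$, and cable its strands accordingly. Crossings between different $\sigma$ can be changed freely, so the closed braid splits into one braid for each $\sigma$. By \eqref{eq:green} and the definition of $P_\Lambda$, the number \eqref{eq:trace} is the right-hand side of the proposition, multiplied by $\sigma(-1)$ for each crossing of two $\sigma$-strands. The number of these crossings has the parity of $\sum_i(r_i-1)|\lambda_i^\sigma|$. The resulting sign is exactly the one which converts $\chi_i((-1)^{r_i-1}h_i)$ into $\chi_i(h_i)$.
\end{proof}

\begin{cor}\label{cor:leaves}
Condition {\rm(c)} of Theorem~\ref{thm:main} implies that $P_\Lambda(\lambda;0,u)=P_{\Lambda'}(\lambda;0,u)$ for all $\lambda$.
\end{cor}

\begin{proof}
We argue by induction on $\sum n_i$, where $n=|\lambda|$. For each tuple of partitions $\nu$ with $|\nu|=n$, choose a generic class $\mathcal C_\nu$ whose eigenvalues have multiplicities $\nu$. Spread out these classes, the quotients and the isomorphisms over a finitely generated ring, and reduce to finite fields $\F_q$ with $q$ arbitrarily large. The number $q^{-B(n,n)/2}|\MB(\Lambda,\mathcal C_\nu)(\F_q)|$ is the same for $\Lambda$ and $\Lambda'$. Indeed, either both varieties are empty, or $B(n,n)=B'(n,n)$ by \eqref{eq:dim}.

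By orthogonality of characters and Proposition~\ref{prop:count}, this number is
\[
\frac{q-1}{|Z(\mathcal C_\nu)(\F_q)|}\sum_\chi\overline{\chi(\mathcal C_\nu)}\prod_\sigma P_\Lambda(\lambda^\sigma;0,q^{-d(\sigma)}),
\]
where $\chi$ runs over the irreducible characters of $\prod\GL_{n_i}(\F_q)$. By induction, the terms for $\Lambda$ and $\Lambda'$ agree unless $\chi$ involves a single $\sigma$, with $d(\sigma)=1$. In that case $\chi$ is a unipotent character $\chi^\lambda$ twisted by $\sigma\circ\prod\det$, and this twist is trivial on $\mathcal C_\nu$. Hence
\[
\sum_{|\lambda|=n}\chi^\lambda(\mathcal C_\nu)\,(P_\Lambda-P_{\Lambda'})(\lambda;0,q^{-1})=0\qquad\text{for all }\nu .
\]

It remains to see that the matrix $(\chi^\lambda(\mathcal C_\nu))$ is invertible for large $q$. The unipotent characters span the same space as the permutation characters on flags of the various types $\mu$. The number of such flags fixed by an element of $\mathcal C_\nu$ is a sum of products of $q$-multinomial coefficients. The sum is indexed by the nonnegative integral matrices with margins $\mu$ and $\nu$. At $q=0$ we obtain the Gram matrix $\langle h_\mu,h_\nu\rangle$, which is invertible.
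\end{proof}

\subsection{The limit formula}

\begin{thm}\label{thm:limit}
Let $\Lambda$ be nondegenerate and let $n$ be ample. Fix $\ell\ge1$ and dominant weights $\mu_i\in\Z^\ell$, and put $\lambda_i=\mu_i+tn_i\mathbf 1$. There is $\varepsilon>0$ such that, for all large $t$,
\[
u^{B(|\lambda|,|\lambda|)/2\ell}\,P_\Lambda(\lambda;0,u)=\frac{(u)_1\cdots(u)_{\ell-1}}{(u)_\infty^\ell}\,J_\ell(\mu)+O(u^{\varepsilon t}).
\]
\end{thm}

We have to show that the states with more than $\ell$ rows are negligible. The difficulty is that the quadratic form in \eqref{eq:X2} is indefinite. However, it has only one positive direction. This allows an argument like the proof, by the Hodge index theorem, that nef and big divisors on a surface are numerically connected.

\begin{proof}
All constants below are independent of $t$ and of the state.

\emph{Step 1: a Lorentzian form.} Call an edge \emph{inner} if it joins two vertices. For a real function $y$ on the set of edges, put
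\[
Q(y)=(k_{\rm top}-1)y_0^2-\sum_{e\text{ inner}}\rho_e|e|\,y_e^2 .
\]
Let $x$ be the function \eqref{eq:flow}, and let $v_i$ be the vertex just above the $i$-th leaf. Put
\[
w_i=r_i\,n\cdot L(v_i)=(Bn)_i+r_ik_{v_i}n_i>0 .
\]
Write $y_i$ for the value of $y$ on the edge ending at the $i$-th leaf. Since $x_e$ is the derivative of $n\cdot L$ along $e$, the bilinear form of $Q$ satisfies
\begin{equation}\label{eq:bilinear}
Q(y,x)=\sum_iw_iy_i-\sum_v\big(n\cdot L(v)\big)\Big(\sum_c\rho_cy_c-\rho_ey_e\Big).
\end{equation}
In particular $M:=Q(x)=\sum w_in_i$ is positive. As $Q$ has only one positive square, $MQ(y)\le Q(y,x)^2$ for all $y$. If moreover $y_0>0$ and $Q(y)>0$, then $Q(y,x)>0$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{eq:hodge}
MQ(y)\le\max\big(0,Q(y,x)\big)^2\qquad\text{whenever }y_0>0 .
\end{equation}

\emph{Step 2: the exponent of a state.} Let $\widetilde X=X+B(|\lambda|,|\lambda|)/2\ell$, and consider the vector
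\[
W=\sum_iw_i\lambda_i=tM\mathbf 1+\sum_iw_i\mu_i .
\]
Both $\|W\|^2/M$ and $B(|\lambda|,|\lambda|)/\ell+\sum_ir_ik_{v_i}\|\lambda_i\|^2$ are equal to $\ell Mt^2+2t\sum w_i|\mu_i|+O(1)$. By \eqref{eq:X2} and $Y\ge0$,
\[
2\widetilde X\ge\frac{\|W\|^2}M-(k_{\rm top}-1)\|\lambda_0\|^2+\sum_{e\text{ inner}}\rho_e|e|\,\|\lambda_e\|^2-O(1).
\]
We project the state onto the unit vector $\xi=\lambda_0/\|\lambda_0\|$, by putting $y_e=\langle\lambda_e,\xi\rangle$. Then $y_0=\|\lambda_0\|$ and $y_e^2\le\|\lambda_e\|^2$. So \eqref{eq:hodge} gives
\begin{equation}\label{eq:bound}
2M\widetilde X\ge\|W\|^2-\max\big(0,Q(y,x)\big)^2-O(1).
\end{equation}
By \eqref{eq:bilinear},
\[
Q(y,x)=\langle W,\xi\rangle-\sum_v\big(n\cdot L(v)\big)\langle\Delta_v,\xi\rangle,\qquad
\Delta_v=\sum_c\rho_c\lambda_c-\rho_e\lambda_e .
\]
By \eqref{eq:dominance}, each $\Delta_v$ is a nonnegative integral combination of the simple roots $\mathbf e_j-\mathbf e_{j+1}$. The coordinates of $\xi$ decrease, so $\langle\Delta_v,\xi\rangle\ge0$. As $n$ is ample, we get $Q(y,x)\le\|W\|$. Thus $\widetilde X$ is bounded below.

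\emph{Step 3: negligible states.} Call a state \emph{good} if $\lambda_0$ has at most $\ell$ rows and $\xi_\ell-\xi_{\ell+1}\ge1/(2\sqrt\ell)$. We claim that all other states satisfy $Q(y,x)\le\|W\|-\varepsilon'$, for a constant $\varepsilon'>0$.

Suppose first that $\xi_\ell-\xi_{\ell+1}<1/(2\sqrt\ell)$. Then $\xi$ stays at a positive distance from $\mathbf 1/\sqrt\ell$, which is the limit of $W/\|W\|$. So $\langle W,\xi\rangle/\|W\|$ stays below a constant smaller than $1$, and the claim follows. In the remaining case $\lambda_0$ has more than $\ell$ rows. Then the root $\mathbf e_\ell-\mathbf e_{\ell+1}$ occurs in $\sum_v\Delta_v=\sum r_i\lambda_i-\lambda_0$. Hence $\langle\Delta_v,\xi\rangle\ge1/(2\sqrt\ell)$ for some $v$, and the claim follows again.

Since $\|W\|$ grows linearly in $t$, the bound \eqref{eq:bound} shows that $\widetilde X\ge\varepsilon t$ for every state which is not good.

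\emph{Step 4: comparison.} We have $J_\ell(\mu)=J_\ell(\lambda)$, so both sides of the theorem are sums over the same states. By Step 3, the states which are not good contribute $O(u^{\varepsilon t})$ to either side. For a good state, the $\ell$-th row of $\lambda_0$ has length at least $|\lambda_0|/2\ell$, which grows linearly in $t$. Hence
\[
\prod_{\square\in\lambda_0}\big(1-u^{\ell+\mathrm{ct}(\square)}\big)
=\prod_{j=1}^\ell\frac{(u)_{\lambda_{0,j}+\ell-j}}{(u)_{\ell-j}}
=\frac{(u)_\infty^\ell}{(u)_1\cdots(u)_{\ell-1}}+O(u^{\varepsilon t}).
\]
As $\widetilde X$ is bounded below, the theorem follows from \eqref{eq:statesum}, after decreasing $\varepsilon$.
\end{proof}

\begin{cor}\label{cor:full}
Let $\Lambda,\Lambda'$ be nondegenerate. If $P_\Lambda$ and $P_{\Lambda'}$ agree at $a=0$ for all colours, then $B=B'$ and $P_\Lambda=P_{\Lambda'}$.
\end{cor}

\begin{proof}
Let $n$ be ample for $\Lambda$ and let $t$ be large. Apply Theorem~\ref{thm:limit} with $\ell=1$ to $\Lambda$, and Proposition~\ref{prop:count} with trivial characters to $\Lambda'$. They show that the number of points of $\fM_{tn}(\Lambda')$ is a nonzero rational function of $q$ of degree $t^2(B+B')(n,n)/2$. This degree is the dimension $t^2B'(n,n)$. So the two quadratic forms agree on an open cone, and $B=B'$.

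By Lemma~\ref{lem:fundamental}, some $n$ is now ample for both collections. Theorem~\ref{thm:limit} shows that $P_\Lambda(\mu;a,u)$ and $P_{\Lambda'}(\mu;a,u)$ agree at $a=u^\ell$ for all large $\ell$. They are polynomials in $a$, so they are equal.
\end{proof}

\section{The classification}\label{sec:class}

It remains to recover $\Lambda$ from $B$ and $P_\Lambda$. We use the value at $a=0$ for one positive circle, and the behaviour at $a=1$ for everything else.

\subsection{One positive circle}

\begin{prop}\label{prop:knot}
Let $I,I'$ be reduced circles. Suppose that, for infinitely many $n$, the series $P_I((n);0,u)$ and $P_{I'}((n);0,u)$ agree up to a power of $u$. Then $I$ and $I'$ have the same levels.
\end{prop}

\begin{proof}
Put $\nu_t=\rho_t/\rho_{t-1}\ge2$ and $\sigma_t=\rho_{t-1}k_t$, and define
\[
\theta_0=-1,\qquad\theta_t=\nu_t^2\theta_{t-1}+\nu_t(\nu_t-1)\sigma_t,\qquad
\delta_t=\frac r{\rho_{t-1}}(\theta_{t-1}+\sigma_t).
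\]
(The numbers $r,\delta_1,\dots,\delta_g$ are the analogue of the characteristic sequence of \cite{AM73}.) Since $k_1>2$, we have $\delta_1=r(k_1-1)>r$ and $\theta_1/\nu_1=(\nu_1-1)k_1-\nu_1\ge\frac12$. So $\theta_t>0$ for $t\ge1$. From
\[
\delta_{t+1}>\frac{r\theta_t}{\rho_t}=\frac r{\rho_{t-1}}\big(\nu_t\theta_{t-1}+(\nu_t-1)\sigma_t\big)
\]
we obtain, whenever the terms are defined,
\begin{equation}\label{eq:deltas}
\tfrac r2<\delta_2<\delta_3<\cdots,\qquad\delta_3>r,\qquad
\delta_2\le\delta_1\Rightarrow\nu_1=2,\qquad\delta_2\le r\Rightarrow k_1=\tfrac52 .
\end{equation}

A state is a sequence $\lambda^0,\dots,\lambda^g=(n)$ with $\lambda^{t-1}\trianglelefteq\nu_t\lambda^t$. Let $e_2(\lambda)=\sum_{i<j}\lambda_i\lambda_j$, so that $\kappa(\lambda)=\binom{|\lambda|}2-e_2(\lambda)-b(\lambda)$. By \eqref{eq:X1}, the exponent $X$ exceeds that of the state made of single rows by
\begin{equation}\label{eq:cost}
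X'=\sum_{t=1}^g\Big[(\theta_{t-1}+\sigma_t)\big(e_2(\lambda^{t-1})-e_2(\nu_t\lambda^t)\big)
+\sigma_t\big(b(\lambda^{t-1})-b(\nu_t\lambda^t)\big)\Big].
\end{equation}
Both $e_2$ and $b$ decrease strictly along the dominance order. So each bracket is nonnegative, and vanishes only if $\lambda^{t-1}=\nu_t\lambda^t$. The series
\[
E_n=\sum_{\text{states}}\omega\,u^{X'}/H_{\lambda^0}(u)
\]
therefore has constant term $1$. By assumption, it is the same for $I$ and $I'$ for infinitely many $n$.

Write $E_n=1/(u)_{nr}+\sum_{t=1}^gE_n^{(t)}$, where $E_n^{(t)}$ collects the states in which $\lambda^t$ is a single row and $\lambda^{t-1}$ is not. Then $E_n^{(t)}$ depends only on $n,r,k_1,\dots,k_t$. It contains a unique state with least $X'$. In this state $\lambda^{t-1}=(nr/\rho_{t-1}-1,1)$, all other brackets vanish, and $\omega=-1$. Hence
\begin{equation}\label{eq:leading}
E_n^{(t)}=-u^{n\delta_t-\theta_{t-1}}+\cdots,\qquad
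\frac1{(u)_{nr}}-\frac1{(u)_\infty}=-u^{nr+1}+\cdots .
\end{equation}
These leading terms all have the same sign, so they cannot cancel. We now read off the levels from $E_n$ for large $n$.

\emph{The ramification.} By \eqref{eq:deltas} and \eqref{eq:leading}, the order of $E_n-1/(u)_\infty$ is $nr+1$, unless $g\ge2$ and $\delta_2\le r$. In that case it is $n\delta_2-1$, and $k_1=5/2$. The constant term of this affine function of $n$ tells the two cases apart. In the first case we know $r$.

In the second case we know $\delta_2$, and we look more closely at $E_n^{(2)}$. If $\lambda^1$ has at least two boxes outside its first row, then $X'\ge2n\delta_2-O(1)$. If it has one such box and $\lambda^0$ has at least three, then $X'\ge n(\delta_1+\delta_2)-O(1)$. Two states remain, with $\lambda^0=(nr-2,2)$ and $\lambda^0=(nr-2,1,1)$. They have $(\omega,X')=(-1,n\delta_2-1)$ and $(1,n\delta_2+3)$, respectively. Therefore
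\[
E_n^{(2)}=-u^{n\delta_2-1}\frac{1+u^2}{(1-u)(u)_\infty}+O\big(u^{2n\delta_2-O(1)}\big).
\]
Subtract the explicit term from $E_n-1/(u)_\infty$. As $2\delta_2$, $\delta_1$ and $\delta_3$ exceed $r$, the difference has order $nr+1$. So we know $r$ in this case too.

\emph{The first level.} The order of $E_n-1/(u)_{nr}$ is either $n\delta_1+1$ or $n\delta_2-\theta_1$, and the sign of the constant term tells which. In the first case $k_1=1+\delta_1/r$. In the second case $\nu_1=2$ by \eqref{eq:deltas}, so $k_1=2+\theta_1/2$.

\emph{The other levels.} Suppose that $t\ge2$ and that $k_1,\dots,k_{t-1}$ are known. There is a further level if and only if $\rho_{t-1}<r$. In that case we subtract the known terms from $E_n$. What is left has order $n\delta_t-\theta_{t-1}$, which determines $k_t$.
\end{proof}

\subsection{Alexander divisors}

Suppose that $L(v)\ne0$ for all vertices $v$. This holds for a single circle of slope $\le1$, and for a pair $(I,J)$ with $B_{IJ}>0$. These are the only cases that we need. In the free abelian group on $(\Q^m\setminus\{0\})/\pm1$, define
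\[
D(\Lambda)=-[\mathbf r]+\sum_v\Big(\sum_c[\rho_cL(v)]-[\rho_eL(v)]\Big),\qquad\mathbf r=(r_1,\dots,r_m).
\]
This records the factors in the formula of \cite{EN85} for the Alexander polynomial of the link.

\begin{lemma}\label{lem:alexander}
If $P_\Lambda=P_{\Lambda'}$ and both divisors are defined, then $D(\Lambda)=D(\Lambda')$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a symmetric function of degree $x>0$. Write its image under $p_j\mapsto1-y^j$ as $(1-y)\psi(y)$. For the Schur function of the hook $(x-j,1^j)$ one has $\psi=(-y)^j$, and $\psi=0$ for all other Schur functions. So $\nabla^k$ replaces $\psi(y)$ by $\psi(u^{kx}y)$, up to a power of $u$. The plethysm $p_j\circ{}$ substitutes $y^j$ for $y$ in $(1-y)\psi(y)$. Evaluating on products of power sums also gives
\[
\lim_{a\to1}\frac{\mathrm{ev}_a(\Psi)}{1-a}=\frac{u^{x/2}\psi(1)}{1-u^x}.
\]

Apply these rules to \eqref{eq:cabling}, with colours $\lambda_i=(n_i)$ and $n_i>0$. The function $\Phi_e$ has degree $x_e$. Descending the tree, we find that the product at the vertex $v$ is evaluated at $y=u^{\rho_en\cdot L(v)}$. Hence, up to a power of $u$,
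\[
\lim_{a\to1}\frac{P_\Lambda(\lambda;a,u)}{1-a}=\frac1{1-u^{n\cdot\mathbf r}}
\prod_v\frac{\prod_c(1-u^{\rho_cn\cdot L(v)})}{1-u^{\rho_en\cdot L(v)}}.
\]
The functions $1-u^s$, $s\in\Q_{>0}$, are multiplicatively independent modulo monomials. Choose $n$ such that $\zeta\mapsto|n\cdot\zeta|$ is nonzero and injective on the finitely many classes $\pm\zeta$ which occur for $\Lambda$ and $\Lambda'$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:negative}
The levels of a circle $I$ of slope $\le1$ are determined by $B_{II}$ and $D(I)$.
\end{lemma}

\begin{proof}
All levels are smaller than $1$. So the numbers $a_t=-\alpha_I(k_t)$ are positive and increasing, and
\[
D(I)=-[r]+\sum_t\big([r\rho_ta_t]-[r\rho_{t-1}a_t]\big).
\]
By \eqref{eq:parts}, the homomorphism $[s]\mapsto|s|$ sends $D(I)$ to $-B_{II}-2r$. This determines $r$. There is no cancellation in $D(I)+[r]$, because $\rho_0a_1<\rho_1a_1<\rho_1a_2<\rho_2a_2<\cdots$. So we know all $\rho_t$ and $a_t$. Finally, $k_1=1-a_1$ and $k_t-k_{t+1}=\rho_t(a_{t+1}-a_t)$.
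\end{proof}

Now consider a pair $(I,J)$ with $B_{IJ}>0$. Put $l_0=k_{IJ}$ and $\alpha_0=\alpha_I(l_0)=\alpha_J(l_0)>0$. Let $l_1>\dots>l_p$ be the levels of $J$ below $l_0$, and let $\varrho_s$ be the index of the edge just below the height $l_s$ on the half-line of $J$. Separating the contributions of the two circles gives
\begin{equation}\label{eq:pair}
D(I,J)=-[\mathbf r]+\sum_{t=1}^g\big([\rho_tU_t]-[\rho_{t-1}U_t]\big)
+[\varrho_0V_0]+\sum_{s=1}^p\big([\varrho_sV_s]-[\varrho_{s-1}V_s]\big).
\end{equation}
Here $k_t,\rho_t$ refer to $I$, and
\[
U_t=\big(r_I\alpha_I(k_t),\ r_J\alpha_I(\max(k_t,l_0))\big),\qquad
V_s=\big(r_I\alpha_0,\ r_J\alpha_J(l_s)\big).
\]

\begin{lemma}\label{lem:pair}
Let $(I,J)$ and $(I',J')$ be pairs with $B_{IJ}=B_{I'J'}>0$ and $D(I,J)=D(I',J')$. Suppose that $I$ and $I'$ have the same levels.
\begin{enumerate}[\rm(i)]
\item If $k_{IJ}=k_{I'J'}$, then $J$ and $J'$ have the same levels.
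\item If $I,I'$ are reduced and $J,J'$ are positive, then $k_{IJ}=k_{I'J'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:B} we have $r_J=r_{J'}$. So $\mathbf r$ and the $U_t$ are the same for both pairs, and hence so is the remaining part of \eqref{eq:pair}. The vectors in that part are pairwise distinct and have positive first coordinate. We can therefore read off all $\varrho_s$ and all $\alpha_J(l_s)$. They give the levels of $J$ below $l_0$, since $l_s-l_{s+1}=\varrho_s(\alpha_J(l_s)-\alpha_J(l_{s+1}))$. Its levels above $l_0$ are those of $I$, and $\varrho_0$ tells whether $l_0$ is a level.

(ii) All vectors now lie in the positive quadrant. We compare them by the ratio of the first coordinate to the second. Put $\phi(k)=r_I^2\alpha_I(k)/B_{IJ}$. This function is strictly increasing, and it is the same for both pairs. In \eqref{eq:pair}, the vector $U_t$ has ratio $\phi(\min(k_t,l_0))$, the vectors $\mathbf r$ and $V_0$ have ratio $\phi(l_0)$, and the other $V_s$ have greater ratios.

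Suppose that $l_0=k_{IJ}<k_{I'J'}$. The part of $D(I',J')$ of ratio $\phi(l_0)$ consists only of the term with $k_t=l_0$, if there is one. The same term occurs in $D(I,J)$, because $U_t=(r_I\alpha_I(k_t),B_{IJ}/r_I)$ for both pairs. Hence
\[
-[\mathbf r]+\sum_{k_t>l_0}\big([\rho_t\alpha_I(k_t)\mathbf r]-[\rho_{t-1}\alpha_I(k_t)\mathbf r]\big)+[\varrho_0\alpha_0\mathbf r]=0 .
\]
Applying $[s\mathbf r]\mapsto s$ gives
\[
\sum_{k_t>l_0}(\rho_t-\rho_{t-1})\alpha_I(k_t)+\varrho_0\alpha_0=1 .
\]
Whether $k_1>l_0$ or $k_1\le l_0$, the left-hand side is at least $\alpha_I(k_1)=k_1-1>1$. This is a contradiction, and we conclude by symmetry.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{thm}\label{thm:homfly}
If $B=B'$ and $P_\Lambda=P_{\Lambda'}$, then there are transformations $\varphi,\varphi'$ such that $\varphi\Lambda$ and $\varphi'\Lambda'$ are collections which are admissible deformations of each other.
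\end{thm}

\begin{proof}
The assumptions are invariant under transformations and pass to subcollections. By Lemma~\ref{lem:deform}, it suffices to transform $\Lambda$ and $\Lambda'$ so that corresponding circles have the same levels. We use Lemma~\ref{lem:alexander} without further mention.

Suppose first that some $B_{ii}$ is negative, say $B_{11}$. Put both collections in normal form, with the same $d$. By \eqref{eq:normal}, the set $S_0=\{i:B_{1i}\le0\}$ is the same for both. For $i\in S_0$ the levels agree by Lemma~\ref{lem:negative}. For $j\in S_1$ we have $k_{1j}=k'_{1j}=(d+1)/d$, so the levels agree by Lemma~\ref{lem:pair}(i).

Otherwise all circles are positive. Transform $I_1$ and $I_1'$ into reduced circles. By Lemma~\ref{lem:dichotomy}, all other circles stay at $\infty$. The levels of $I_1$ and $I_1'$ agree by Proposition~\ref{prop:knot}. Those of the other circles agree by Lemma~\ref{lem:pair}(ii) and (i).
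\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:algebraic} gives (a)$\Rightarrow$(b). Restricting to $\{h\in\mathcal C\}$ and passing to coarse spaces gives (b)$\Rightarrow$(c). Lemma~\ref{lem:link} gives (a)$\Rightarrow$(d).

Each of (c) and (d) implies that $P_\Lambda$ and $P_{\Lambda'}$ agree at $a=0$. For (c) this is Corollary~\ref{cor:leaves}, and for (d) it holds because $P_\Lambda$ is a link invariant. Corollary~\ref{cor:full} and Theorem~\ref{thm:homfly} then give (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray}]
(i) By Theorem~\ref{thm:limit} with $\ell=1$, the stacks are nonempty for large $t$. Comparing dimensions gives $B(n,n)=B'(n,n)$. Spread out the isomorphisms, and apply Proposition~\ref{prop:count} to unipotent characters. This gives $P_\Lambda(\lambda;0,u)=P_{\Lambda'}(\lambda;0,u)$ whenever $|\lambda|=tn$, for infinitely many $t$.

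Fix $\ell\ge2$. Infinitely many of these $t$ are congruent modulo $\ell$ to some $t_0$. By Theorem~\ref{thm:limit}, we have $J_\ell(\mu)=J'_\ell(\mu)$ for all dominant $\mu$ with $|\mu|=t_0n$. These $\mu$ give a Zariski dense set of $m$-tuples of weights of $\mathfrak{sl}_\ell$. After the substitution $u=e^\hbar$, each Taylor coefficient of $J_\ell(\mu)$ is the trace of a fixed element of $U(\mathfrak{sl}_\ell)^{\otimes m}$, and hence is a polynomial in the weights (cf.\ \cite{MM95}). So $J_\ell=J'_\ell$ for all colours.

Now let each $\mu_i$ be empty or a single box. Then $P_\Lambda(\mu;u^\ell,u)$ is a Laurent polynomial in $u^{1/2}$, whose value at $u=1$ is a power of $\ell$. The same holds for $\Lambda'$. The equality $J_\ell=J'_\ell$ thus forces $B(|\mu|,|\mu|)\equiv B'(|\mu|,|\mu|)$ modulo $\ell$. As $\ell$ is arbitrary, $B=B'$. It follows that $P_\Lambda=P_{\Lambda'}$, and Theorem~\ref{thm:homfly} applies.

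(ii) By Proposition~\ref{prop:count}, the series $P((n);0,u)$ of the two circles agree up to a power of $u$, for infinitely many $n$. Both circles are positive, since they are nondegenerate. Transform them into reduced circles, which does not change $P$. By Proposition~\ref{prop:knot} they now have the same levels, so they are admissible deformations of each other.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The case of one level}

Let $\Lambda(k,m)$ consist of $m$ distinct circles $\cir{c_iz^k}$ with $c_i\neq0$, where $k=s/r>1$ is in lowest terms. This includes the setting of \cite{DH24}. Here $B_{ij}=r(s-r)$ for $i\ne j$, and $B_{ii}=r(s-r)-s$. For $m\ge2$, the matrix $B$ determines the unordered pair $\{r,s-r\}$. For $m=1$, the collection is nondegenerate when $r\ge2$ and $s-r\ge2$, and then either the circle or its Fourier transform is reduced.

Hence nondegenerate collections $\Lambda(k,m)$ and $\Lambda(k',m)$ have the same wild character varieties if and only if $k'=k$ or $k'=k/(k-1)$. The Fourier transform accounts for all coincidences between these families.

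\subsection{Two collections with the same diagram}\label{ex:diagram}

Let $\Lambda=(\cir{z^3},\cir{z^{3/2}})$ and $\Lambda'=(\cir{z^5},\cir0)$. Each of the four circles is equivalent to $\cir0$, and both collections have $B_{11}=B_{22}=-1$ and $B_{12}=4$. So both diagrams consist of two vertices joined by four edges. However,
\[
D(\Lambda)=[(2,4)]-[(1,2)]+[(4,2)]-[(2,1)],\qquad D(\Lambda')=[(4,4)]-[(1,1)].
\]
The collections are therefore not equivalent. By Theorem~\ref{thm:main}, there is a generic class $\mathcal C$ for which $\MB(\Lambda,\mathcal C)$ and $\MB(\Lambda',\mathcal C)$ are not isomorphic.

\subsection{The case of $\cir{z^{8/3}}$ and $\cir{z^{5/2}+z^{3/4}}$}\label{ex:cable}

Both circles are reduced and have $B=7$. Their links are the $(3,5)$ torus knot and a cable of the trefoil. For multiplicity one, each has a single wild character variety, of dimension $8$. In the notation of Proposition~\ref{prop:knot}, it has $q^8(1-u)E_1$ points over $\F_q$. Formula \eqref{eq:cost} gives, respectively,
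\begin{gather*}
E_1=\frac1{H_{(3)}}-\frac{u^6}{H_{(2,1)}}+\frac{u^{13}}{H_{(1^3)}},\\
E_1=\frac1{H_{(4)}}-\frac{u^7}{H_{(3,1)}}+\frac{u^{11}-u^4}{H_{(2,2)}}+\frac{u^8}{H_{(2,1,1)}}-\frac{u^{17}}{H_{(1^4)}}.
\end{gather*}
In both cases the number of points is
\[
q^8+q^6+q^5+q^4+q^3+q^2+1 .
\]
So the count for a single variety does not determine the circle. Multiplicity two separates them: by \eqref{eq:leading}, the series $E_2-1/(u)_\infty$ has order $7$ for the first circle and order $9$ for the second.

\end{document}
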